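# Non-isomorphic groups of odd order with isomorphic integral group rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** For any two distinct primes $p,q$ we construct non-isomorphic groups of order $p^aq^b$ and derived length 3 whose integral group rings are isomorphic. This answers the integral isomorphism problem negatively for groups of odd order and for groups of derived length 3. We also construct non-isomorphic groups of odd order that are not distinguished by their twisted group rings over any commutative ring, answering a question of Margolis and Schnabel.

## 1. Introduction

Higman's isomorphism problem (ISO) asks whether $\mathbb ZG\cong\mathbb ZH$ implies $G\cong H$ for finite groups $G$ and $H$.

### Previous results

The answer is positive for:

- metabelian groups (Whitcomb [15]);
- $p$-groups and, more generally, abelian-by-nilpotent groups (Roggenkamp and Scott [13]; see [8, §3]);
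- nilpotent-by-abelian groups (Kimmerle; see [14, Section XII]).

Hertweck [4] found a counterexample of order $2^{21}\cdot97^{28}$ and derived length 4. His construction starts from a non-inner group automorphism that becomes inner in the integral group ring. Groups of odd order have no such automorphisms [6], so this method does not apply to them. The survey of Margolis and del Río [8, Problem 1] singles out two open cases: **groups of odd order** and **groups of derived length 3**.

Margolis and Schnabel [9], who also mention the odd order problem, introduced a finer relation. For a commutative ring $R$, write $G\sim_RH$ if there is a group isomorphism $\psi:H^2(G,R^\times)\to H^2(H,R^\times)$ such that the twisted group rings $R^\alpha G$ and $R^{\psi(\alpha)}H$ are isomorphic for every class $\alpha$. For groups of odd order, $G\sim_{\mathbb Z}H$ just means $\mathbb ZG\cong\mathbb ZH$.

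They asked whether groups with $G\sim_FH$ for all fields $F$ must be isomorphic [10, Problem 1.2]. In [11] they found groups of order $p^4$ that are equivalent over all fields of characteristic different from $p$. They also showed that Dade's groups [2], which have isomorphic group algebras over every field, are distinguished by $\sim_{\mathbb Q}$.

### New results

**Theorem A.** *For any two distinct primes $p,q$ there are non-isomorphic groups $G,H$ of order $p^aq^b$ and derived length $3$ with $\mathbb ZG\cong\mathbb ZH$. Each has a normal subgroup of nilpotency class $2$ with quotient of class $2$. In particular, (ISO) fails for groups of odd order. One such pair has order $3^{16}\cdot17^{2970}$.*

By the positive results above, Theorem A is sharp in three respects:

- (ISO) holds for all $\pi$-groups if and only if the set of primes $\pi$ has at most one element.
- (ISO) holds for all groups of derived length at most $d$ if and only if $d\le2$.
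- Neither occurrence of "class 2" can be replaced by "abelian".

**Theorem B.** *There are non-isomorphic groups $G,H$ of odd order such that $G\sim_RH$ for every commutative ring $R$. The isomorphisms of twisted group rings can be taken to be $R$-linear.*

### Method

Our groups are semidirect products $Q\rtimes\Gamma$ whose actions differ by an automorphism of a quotient of $\Gamma$. Hertweck's groups have the same general shape. The use of different isomorphisms at different primes goes back to Dade [2], and the strategy of gluing them to Roggenkamp, Scott and Kimmerle [7, 14].

We first embed $H$ as a basis of $\mathbb Z[1/p]G$, using a central unit of order $p$ in $\mathbb Z[1/p]\Gamma$. An explicit unit $u$ conjugates this basis into $\mathbb Z[1/q]G$. The groups are designed so that $u$ is a product of unipotent elements. A patching argument then factors $u$ and gives a conjugate of $H$ inside $\mathbb ZG$. No computer calculation is used.

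**Conventions.** Groups are finite, except for coefficient groups and unit groups. Actions are on the left. Throughout, $p$ is an odd prime and $q\ne p$ is a prime. For a subgroup $X$ we put $\widehat X=|X|^{-1}\sum_{x\in X}x$.

## 2. Three lemmas

Call a unit of a ring *elementary* if it is a product of elements $1+n$ of that ring with $n^2=0$. The first lemma is a simple form of Quillen's patching argument [12].

**Lemma 1.** *Let $X$ be a group and $u$ an elementary unit of $\mathbb Z[1/pq]X$. Then $u=u_1u_2$, where $u_1$ is a unit of $\mathbb Z[1/p]X$ and $u_2$ is a unit of $\mathbb Z[1/q]X$.*

*Proof.* Write $u=\prod_j(1+n_j)$ with $n_j^2=0$, and put $P(T)=\prod_j(1+Tn_j)$ for a central indeterminate $T$.

Both $P(T)$ and $P(T)^{-1}$ are polynomials over $\mathbb Z[1/pq]X$ with constant term $1$. So $P(m)^{\pm1}\in\mathbb Z[1/p]X$ whenever the integer $m$ is divisible by a sufficiently high power of $q$.

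Since $P(1)=u$, both $P(T)^{-1}u$ and its inverse are polynomials in $T-1$ with constant term $1$. Their values at $m$ lie in $\mathbb Z[1/q]X$ whenever $m-1$ is divisible by a sufficiently high power of $p$.

Choose $m$ satisfying both conditions, and take $u_1=P(m)$ and $u_2=P(m)^{-1}u$. ∎

The second is a form of Whitehead's lemma.

**Lemma 2.** *In a ring, let $\kappa_i$ $(i\in\mathbb F_p)$ be orthogonal idempotents and $g$ a unit with $g\kappa_ig^{-1}=\kappa_{i+1}$. Let $y$ commute with $g$ and all $\kappa_i$, and suppose $y^p=1$. If $m_i\in\mathbb F_p$ and $\sum_i m_i=0$, then*
$$1-\sum_i\kappa_i+\sum_i\kappa_iy^{m_i}$$
*is an elementary unit.*

*Proof.* Fix $1\le i\le p-1$. Put $x_j=g^iy^j\kappa_0$ and $x_j'=\kappa_0y^{-j}g^{-i}$. Then $x_j=\kappa_ix_j\kappa_0$ and $x'_j=\kappa_0x'_j\kappa_i$, so both have square zero. Also $x_jx_l'=y^{j-l}\kappa_i$ and $x_j'x_l=y^{l-j}\kappa_0$. Hence
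$$w_j:=(1+x_j)(1-x_j')(1+x_j)=1-\kappa_0-\kappa_i+x_j-x_j'$$
is elementary, and so is
$$w_jw_0^{-1}=1-\kappa_0-\kappa_i+\kappa_iy^j+\kappa_0y^{-j}.$$
Take $j=m_i$ and multiply over $i=1,\dots,p-1$. ∎

The third lemma supplies the idempotents. Write $e_\chi$ for the central idempotent of an irreducible complex character $\chi$, and $\varphi$ for Euler's function.

**Lemma 3.** *Let a group $E$ act on an $r$-group $X$, where $r$ is prime and $p\nmid\varphi(\exp X)$. Let $f:E\to\mathbb F_p$ be a homomorphism. Let $\mathcal X\subseteq\operatorname{Irr}(X)$ be stable under $E$ and under Galois conjugation. Suppose that the stabilizer in $E$ of every $\chi\in\mathcal X$ lies in $\ker f$. Then there are orthogonal central idempotents $\kappa_i\in\mathbb Z[1/r]X$ $(i\in\mathbb F_p)$ with*
$$\sum_i\kappa_i=\sum_{\chi\in\mathcal X}e_\chi,\qquad g(\kappa_i)=\kappa_{i+f(g)}\quad(g\in E).$$

*Proof.* Let $\mathcal G$ be the Galois group of the field of $(\exp X)$-th roots of unity over $\mathbb Q$. The group $E\times\mathcal G$ acts on $\mathcal X$. If $(g,\gamma)$ fixes $\chi$, then so does $g^{|\mathcal G|}$. Since $p\nmid|\mathcal G|$, this forces $f(g)=0$.

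By choosing orbit representatives, we therefore obtain a function $\nu:\mathcal X\to\mathbb F_p$ with $\nu((g,\gamma)\chi)=\nu(\chi)+f(g)$. Put $\kappa_i=\sum_{\nu(\chi)=i}e_\chi$. The coefficients of $|X|\kappa_i$ are Galois-invariant algebraic integers, so they lie in $\mathbb Z$. ∎

## 3. The groups

From now on assume that $q\not\equiv1\pmod p$.

Let $F=\mathbb F_{p^3}$, with trace $\operatorname{Tr}:F\to\mathbb F_p$. Let $k$ be a finite field of characteristic $q$ such that $p^2$ divides $|k|-1$. Fix $\omega\in k^\times$ of order $p$.

### 3.1 The group $\Gamma$

Define an abelian group of order $p^4$ by
$$C=\{(e,\xi)\in(F,+)\times k^\times:\ \xi^p=\omega^{\operatorname{Tr}e}\},$$
and put $\tau=(0,\omega)\in C$. Then $(e,\xi)^p=\tau^{\operatorname{Tr}e}$.

Let $c=(e,\xi)\in C$ act on the additive group $A=F^4$ by
$$c\cdot(a,y,w,b)=\bigl(a,\ y+ea,\ w,\ b+ew+(ey+\tfrac12e^2a)^p\bigr).\tag{1}$$
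This is an action by automorphisms, because the $p$-th power map is additive and
$$(ey+\tfrac12e^2a)+\bigl(e'(y+ea)+\tfrac12e'^2a\bigr)=(e+e')y+\tfrac12(e+e')^2a.$$
Put
$$Z=\{(0,0,0,b)\},\qquad B=\{(0,0,w,b)\},\qquad Y=\{(0,y,w,b)\},\qquad z=(0,1,0,0).$$
From (1) we read off
$$(c-1)A\subseteq Y,\qquad(c-1)Y\subseteq Z,\qquad(c-1)Z=0,\tag{2}$$
$$(c-1)A=\{(0,y,0,b):y,b\in F\}\quad\text{if }e\ne0.\tag{3}$$
Inside semidirect products and group rings we write $A$ multiplicatively.

We treat two choices of a group $\Gamma=\Delta\rtimes C$ together.

**Case I** (for Theorem A). Take $\Delta=A$. Then $|\Gamma|=p^{16}$.

**Case II** (for Theorem B). Assume that $q\ge5$ has multiplicative order $3$ modulo $p$. This forces $p\ge7$; an example is $p=7$, $q=11$. Define automorphisms of $V=A\oplus A$ by
$$t(x_0,x_1)=(x_0+x_1,x_1),\qquad s(x_0,x_1)=(x_0,qx_1).$$
They have orders $p$ and $3$, and $s^{-1}ts=t^q$. Take $\Delta=V\rtimes\langle t,s\rangle$. Let $C$ act diagonally on $V$ and trivially on $\langle t,s\rangle$. Identify $A$ with $A\oplus0$.

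In both cases $q\nmid|\Gamma|$ and $A$ is central in $\Delta$. By (1) and (2):

- $A$, $B$ and $Y$ are normal in $\Gamma$;
- $Z$ and $\tau$ are central in $\Gamma$;
- $Y/B$ is central in $\Gamma/B$.

Define homomorphisms $f:\Gamma\to\mathbb F_p$ and $\lambda:\Gamma\to k^\times$, both trivial on $\Delta$, by
$$f(e,\xi)=\operatorname{Tr}e,\qquad\lambda(e,\xi)=\xi.$$
The map $f$ is surjective. We claim that
$$g^p\in B\,\tau^{f(g)}\quad\text{for every $p$-element }g\in\Gamma.\tag{4}$$

In Case I, write $g=xc$ with $x\in A$ and $c\in C$. In characteristic $p$ we have $1+c+\dots+c^{p-1}=(c-1)^{p-1}$. So $g^p=\bigl((c-1)^{p-1}x\bigr)c^p$, and the first factor lies in $Z$ by (2).

In Case II, write $g=xh$ with $x\in V$ and $h=t^jc$. By (2), $(h-1)^3$ kills both $A$ and $V/A$. As $p-1\ge6$, the same formula gives $g^p=h^p=c^p$. This proves (4).

Finally, $zB$ is central of order $p$ in $\Gamma/B$, and $f(z)=0$. Hence
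$$\sigma:gB\longmapsto gz^{f(g)}B$$
is an automorphism of $\Gamma/B$.

### 3.2 The group $Q$

Let $U=BC$, and let $\Omega=\Gamma/U$ with base point $o=U$. Both $B$ and $\tau$ act trivially on $\Omega$. The action of $Y$ on $\Omega$ commutes with that of $\Gamma$.

Call the $Y$-orbits on $\Omega$ *blocks*. They are permuted by $\Gamma$, and each has $|Y:B|=p^3$ points. An element of $\Gamma$ that fixes a point fixes every point of its block.

Let $M$ be the algebra of functions $\Omega\to k$, with pointwise multiplication and the permutation action of $\Gamma$. Let $D\subseteq M$ be the subalgebra of functions that are constant on blocks. Define a $q$-group on the set $Q=D\times M\times M$ by
$$(d,m,n)(d',m',n')=(d+d',\ m+m',\ n+n'+dm').$$
Its commutators are
$$[(d,m,n),(d',m',n')]=(0,0,\ dm'-d'm).\tag{5}$$
So the derived subgroup $Q'=\{(0,0,n)\}$ is central in $Q$. We identify it with $M$.

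Let $\Gamma$ act on $Q$ by
$$\rho_0(g)(d,m,n)=\bigl(\lambda(g)\,gd,\ \lambda(g)\,gm,\ \lambda(g)^2\,gn\bigr).$$
This action factors through $\Gamma/B$. Composing with $\sigma$ gives a second action, $\rho_1(g)=\rho_0(gz^{f(g)})$. Our groups are
$$G=Q\rtimes_{\rho_0}\Gamma,\qquad H=Q\rtimes_{\rho_1}\Gamma.$$

Under both actions $\tau$ acts by
$$(d,m,n)\mapsto(\omega d,\ \omega m,\ \omega^2n).\tag{6}$$
Since $p$ is odd, $\tau$ fixes only the identity of $Q$.

## 4. The groups are not isomorphic

Let $U_1\supseteq B$ be the subgroup of $\Gamma$ with $U_1/B=\sigma^{-1}(U/B)$. Explicitly,
$$U_1=\{\,(0,-\operatorname{Tr}e,w,b)\,c\ :\ w,b\in F,\ c=(e,\xi)\in C\,\}.$$

**Lemma 4.** *There is no abelian subgroup $C_1$ with $U_1=BC_1$.*

*Proof.* Suppose there is one. Let $e_1,e_2,e_3$ be an $\mathbb F_p$-basis of $F$. Then $C_1$ contains elements $x_ic_i$ with $c_i=(e_i,\xi_i)$ and $x_i=(0,-\operatorname{Tr}e_i,w_i,b_i)$. These elements commute, so $(c_i-1)x_j=(c_j-1)x_i$. By (1), this says
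$$e_iw_j-e_jw_i=e_i^p\operatorname{Tr}e_j-e_j^p\operatorname{Tr}e_i.$$
Multiply by $e_l$ and sum over the three cyclic permutations $(l,i,j)$ of $(1,2,3)$. The left side sums to zero. The right side sums to
$$\det\bigl(e_i,\ e_i^p,\ \operatorname{Tr}e_i\bigr)_{i=1}^3=\det\bigl(e_i,\ e_i^p,\ e_i^{p^2}\bigr)_{i=1}^3.$$
This determinant is nonzero, because the three automorphisms of $F$ are linearly independent over $F$. This is a contradiction. ∎

**Proposition 5.** *In both cases, $G\not\cong H$.*

*Proof.* We recover $B$ and $U$ from the action of $\Gamma$ on $Q'$.

*Step 1: under both actions, the kernel of $\Gamma$ on $Q'$ is $B$.* Since $\sigma$ is an automorphism of $\Gamma/B$, it suffices to treat $\rho_0$. Suppose $g$ acts trivially on $Q'$. Then $g$ acts trivially on $\Omega$, and $\lambda(g)^2=1$, so $\lambda(g)=1$. Thus $g\in Bc$ for some $c=(e,1)\in C$ that acts trivially on $\Omega$.

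The commutators of $c$ with $A$ then act trivially on $\Omega$ too. Hence $(c-1)A\subseteq A\cap U=B$. By (3), $e=0$, and so $g\in B$.

*Step 2: a characteristic family of subgroups.* Let $\mathcal L$ be the set of those subgroups $[x,Q]$, $x\in Q$, that have order $|k|$. It is invariant under $\operatorname{Aut}(Q)$.

For $x=(d,m,n)$, formula (5) gives $[x,Q]=dM+Dm$. If $d\ne0$, this $k$-space has dimension at least $p^3$. If $d=0$, its dimension is the number of blocks meeting the support of $m$. Therefore
$$\mathcal L=\{km:\ 0\ne m\in M\text{ is supported on a single block}\}.$$

Under $\rho_0$, the line spanned by the indicator function of $o$ has stabilizer $U$. Moreover, each $km\in\mathcal L$ is invariant under the stabilizer of any point of its block. So the $\rho_0$-stabilizer of every member of $\mathcal L$ contains a conjugate of $U$. Consequently its $\rho_1$-stabilizer contains a conjugate of $U_1$.

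*Step 3.* Suppose $\phi:G\to H$ is an isomorphism. It preserves the normal Sylow $q$-subgroup $Q$, and so induces an automorphism $\pi$ of $\Gamma$. Since $Q'$ is central in $Q$, we have $\phi\circ\rho_0(g)=\rho_1(\pi(g))\circ\phi$ on $Q'$.

By Step 1, $\pi(B)=B$. By Step 2, $\pi(U)$ is the $\rho_1$-stabilizer of a member of $\mathcal L$, so it contains a conjugate of $U_1$. As $|U|=|U_1|$, the group $\pi(U)=B\,\pi(C)$ is conjugate to $U_1$. This contradicts Lemma 4. ∎

## 5. The integral group rings are isomorphic

All calculations in this section take place in $\mathbb QG$ and apply to both cases.

### 5.1 A central unit

For $\beta\in F^\times$ put
$$Z_\beta=\{(0,0,0,b):\operatorname{Tr}(\beta^pb)=0\},\qquad z_\beta=(0,1,-\beta^{1-p},0)\in zB.$$
As $\beta$ runs over representatives of $F^\times/\mathbb F_p^\times$, the $Z_\beta$ run over the subgroups of index $p$ in $Z$. So $\widehat Z$ and the elements $\widehat{Z_\beta}-\widehat Z$ are orthogonal idempotents with sum $1$. They are central in $\mathbb Q\Gamma$. Define
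$$\zeta=\widehat Z\,z+\sum_{\beta\in F^\times/\mathbb F_p^\times}(\widehat{Z_\beta}-\widehat Z)\,z_\beta\ \in\ \mathbb Z[1/p]A.$$

**Lemma 6.**

1. *$\zeta^p=1$, and $\zeta$ has augmentation $1$.*
2. *$\zeta$ commutes with $\Gamma$.*
3. *$\zeta x\zeta^{-1}=zxz^{-1}$ for all $x\in Q$.*
4. *If $\chi\in\operatorname{Irr}(A)$ and $\chi(\zeta)\ne1$, then the stabilizer of $\chi$ in $\Gamma$ lies in $\ker f$.*

*Proof.* Part 1 holds because $A$ is elementary abelian and the idempotents are orthogonal with sum $1$.

For part 2, recall that $\Delta$ centralizes $A$. Let $c=(e,\xi)\in C$. Then $(c-1)z\in Z$. Also
$$(c-1)z_\beta=(0,0,0,\ e^p-\beta^{1-p}e)\in Z_\beta,$$
because $\operatorname{Tr}((\beta e)^p-\beta e)=0$. So $c$ fixes each summand of $\zeta$.

Part 3 holds because $z^{-1}\zeta\in\mathbb QB$ and $B$ centralizes $Q$.

For part 4, suppose $\chi$ is fixed by an element outside $\ker f$. Then it is fixed by some $c=(e,\xi)\in C$ with $e\ne0$. So $\chi$ is trivial on $(c-1)A$, which contains $Z$ and $z$ by (3). Hence $\chi(\zeta)=\chi(z)=1$. ∎

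By parts 1–3, the formula
$$\iota(xg)=x\,g\,\zeta^{f(g)}\qquad(x\in Q,\ g\in\Gamma)$$
defines a homomorphism from $H$ to the units of $\mathbb Z[1/p]G$. Indeed, $g\mapsto g\zeta^{f(g)}$ is a homomorphism, and conjugation by $g\zeta^{f(g)}$ acts on $Q$ as $\rho_1(g)$.

The $\mathbb Q$-span of $\iota(H)$ is a subalgebra containing $Q$ and $A$. It therefore contains $\zeta$, and hence all of $\Gamma$. Since $|H|=|G|$, the map $\iota$ extends to an algebra isomorphism $\mathbb QH\to\mathbb QG$.

### 5.2 The conjugating unit

A conjugacy class of $Q$ has $q$-power size. If it is fixed by $\tau$, which has order $p$, it contains an element fixed by $\tau$. By (6), $\tau$ therefore fixes only the identity class. By Brauer's permutation lemma [5, Theorem 6.32], $\tau$ fixes no nontrivial irreducible character of $Q$.

Suppose $g\in\Gamma$ fixes $\chi\in\operatorname{Irr}(Q)$ and $f(g)\ne0$. Applying (4) to the $p$-part of $g$ shows that $\tau$ fixes $\chi$. Hence $\chi$ is trivial.

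Since $p\nmid q(q-1)$, Lemma 3 applies to the set of nontrivial irreducible characters of $Q$. It gives orthogonal central idempotents $\varepsilon_i$ of $\mathbb Z[1/q]Q$ with
$$\sum_i\varepsilon_i=1-\widehat Q,\qquad g\varepsilon_ig^{-1}=\varepsilon_{i+f(g)}\quad(g\in\Gamma).$$

The set $\{\chi\in\operatorname{Irr}(A):\chi(\zeta)\ne1\}$ is stable under $\Gamma$ and under Galois conjugation. By Lemma 6, Lemma 3 applies to it as well. We get orthogonal idempotents $\delta_i\in\mathbb Z[1/p]A$ with
$$\Bigl(1-\sum_i\delta_i\Bigr)(\zeta-1)=0,\qquad g\delta_ig^{-1}=\delta_{i+f(g)}\quad(g\in\Gamma).$$

Put
$$\kappa_i=\varepsilon_i+\widehat Q\,\delta_i,\qquad\kappa_*=1-\sum_i\kappa_i=\widehat Q\Bigl(1-\sum_i\delta_i\Bigr).$$
These are orthogonal idempotents, since $\widehat Q$ is central in $\mathbb QG$ and $\widehat Q\varepsilon_i=0$. They satisfy
$$g\kappa_ig^{-1}=\kappa_{i+f(g)}\quad(g\in\Gamma),\qquad\kappa_*\zeta=\kappa_*.$$
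In particular they commute with $A$, and hence with $\zeta$. Define
$$u=\kappa_*+\sum_{i\in\mathbb F_p}\kappa_i\zeta^i\ \in\ \mathbb Z[1/pq][QA].$$
Then $u^p=1$.

**Lemma 7.** *The unit $u$ is elementary in $\mathbb Z[1/pq]G$. Moreover,*
$$u^{-1}\iota(g)u=g\quad(g\in\Gamma),\qquad u^{-1}\iota(x)u\in\mathbb Z[1/q]Q\quad(x\in Q).$$
*In particular, $u^{-1}\iota(H)u\subseteq\mathbb Z[1/q]G$.*

*Proof.* Since $p$ is odd, $\sum_{i\in\mathbb F_p}i=0$. Apply Lemma 2 with $y=\zeta$, $m_i=i$ and any $g\in\Gamma$ with $f(g)=1$. This shows that $u$ is elementary.

For any $g\in\Gamma$,
$$gu^{-1}g^{-1}=\kappa_*+\sum_i\kappa_{i+f(g)}\zeta^{-i}=u^{-1}\zeta^{f(g)}.$$
Hence $ugu^{-1}=\zeta^{f(g)}g=\iota(g)$.

Now let $x\in Q$, so that $\iota(x)=x$. We have $\widehat Qx=\widehat Q$ and $(1-\widehat Q)u=\sum_i\varepsilon_i\zeta^i$. The $\varepsilon_i$ commute with $x$ and with $\zeta$. By part 3 of Lemma 6,
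$$u^{-1}xu=\widehat Q+\sum_i\varepsilon_i\,\zeta^{-i}x\zeta^i=\widehat Q+\sum_i\varepsilon_i\,z^{-i}xz^i.$$
The last expression lies in $\mathbb Z[1/q]Q$. ∎

### 5.3 Patching

**Proposition 8.** *There is a factorization $u=u_1u_2$ with $u_1$ a unit of $\mathbb Z[1/p]G$ and $u_2$ a unit of $\mathbb Z[1/q]G$. For any such factorization, the map*
$$\Phi(h)=u_1^{-1}\iota(h)u_1\qquad(h\in H)$$
*extends to a ring isomorphism $\mathbb ZH\to\mathbb ZG$.*

*Proof.* The factorization exists by Lemmas 1 and 7. By §5.1, $\Phi$ extends to an isomorphism $\mathbb QH\to\mathbb QG$, and $\Phi(H)\subseteq\mathbb Z[1/p]G$. By Lemma 7, also
$$\Phi(h)=u_2\bigl(u^{-1}\iota(h)u\bigr)u_2^{-1}\in\mathbb Z[1/q]G.$$
Since $\mathbb Z[1/p]\cap\mathbb Z[1/q]=\mathbb Z$, we get $\Phi(H)\subseteq\mathbb ZG$.

It remains to prove surjectivity. Let $v\in\mathbb ZG$, and write $v=\sum_hv_h\Phi(h)$ with $v_h\in\mathbb Q$. Consider the trace of left multiplication by $v\,\Phi(h^{-1})\in\mathbb ZG$ on $\mathbb QG$. Computed in the basis $\Phi(H)$, it equals $|H|v_h$. Computed in the basis $G$, it lies in $|G|\mathbb Z$. Hence $v_h\in\mathbb Z$. ∎

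### 5.4 Proof of Theorem A

Given two distinct primes, call the larger one $p$ and the smaller one $q$. Then $p$ is odd and $q\not\equiv1\pmod p$. Take the groups of Case I. By Propositions 5 and 8, $G\not\cong H$ and $\mathbb ZG\cong\mathbb ZH$.

The set $\Omega$ has $p^6$ points and $p^3$ blocks, so
$$|G|=|H|=p^{16}\,|k|^{2p^6+p^3}.$$
The construction also allows $p=3$, $q=17$ and $|k|=17^2$. This gives order $3^{16}\cdot17^{2970}$.

In either group, $\{(0,m,n)\}\subseteq Q$ is an abelian normal subgroup with quotient $D\rtimes\Gamma$. By (2), $\Gamma'\subseteq Y$, and $Y$ centralizes $D$. So the derived subgroup of $D\rtimes\Gamma$ lies in the abelian group $D\times Y$. Thus the derived length is at most $3$.

Since $\tau$ is fixed-point-free on $Q$, the derived subgroup contains the non-abelian group $Q=[Q,\tau]$. So the derived length is exactly $3$.

Finally, $Q\times B$ is a normal subgroup of class $2$. The quotient $\Gamma/B$ has class $2$ by (2) and (3). ∎

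## 6. Twisted group rings

We now work in Case II, where $G$ and $H$ have odd order. Put
$$N=V\rtimes\langle t\rangle,\qquad S=\langle s\rangle\times C.$$
Then $\Gamma=N\rtimes S$. Both $G$ and $H$ map onto $S$ with kernel $QN$, so their group rings are graded by $S$. We show that $\Phi$ can be chosen to preserve this grading, and that all second cohomology comes from $S$.

**Proposition 9.** *There is an isomorphism $\mathbb ZH\to\mathbb ZG$ of $S$-graded rings.*

*Proof.* We first show that $u$ is already elementary in $\mathbb Z[1/pq][QN]$.

Since $(t-1)V=A$, no irreducible character of $V$ that is nontrivial on $A$ is fixed by $t$. Apply Lemma 3 to these characters, with $E=\langle t\rangle$ and the homomorphism $t^j\mapsto j$. We get orthogonal idempotents $\theta_i\in\mathbb Z[1/p]V$ with
$$\sum_i\theta_i=1-\widehat A,\qquad t\theta_it^{-1}=\theta_{i+1}.$$

By Lemma 7, $u$ commutes with $\ker f$, which contains $N$. So $u$ commutes with $t$ and with the $\theta_i$. Since $\zeta\widehat A=\widehat A$, we have $u\widehat A=\widehat A$. Therefore
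$$u=1-\sum_i\theta_i+\sum_i\theta_iu.$$
Lemma 2, with $y=u$ and all $m_i=1$, shows that $u$ is elementary in $\mathbb Z[1/pq][QN]$.

By Lemma 1 with $X=QN$, we can now choose the factorization in Proposition 8 with $u_1^{\pm1}$ supported on $QN$. As $\zeta$ is also supported on $QN$, the resulting isomorphism $\Phi$ is graded. ∎

**Lemma 10.** *Let a group $E$ act on a group $X$ whose derived subgroup $X'$ is central. Suppose that a central element $\gamma$ of $E$ has no nonzero fixed point on any of*
$$X^{\rm ab},\qquad X^{\rm ab}\otimes X',\qquad\ker\bigl(\Lambda^2X^{\rm ab}\to X'\bigr),$$
*where the last map is the commutator map. Then inflation $H^2(E,J)\to H^2(X\rtimes E,J)$ is an isomorphism for every abelian group $J$ with trivial action.*

*Proof.* Ganea's theorem [3] gives a natural exact sequence
$$X^{\rm ab}\otimes X'\to H_2(X,\mathbb Z)\to\Lambda^2X^{\rm ab}\to X'.$$
For finite modules, bijectivity of $\gamma-1$ passes to submodules, quotients and extensions. So $\gamma-1$ is bijective on $H_1(X,\mathbb Z)$ and $H_2(X,\mathbb Z)$. By the universal coefficient theorem, it is bijective on $H^j(X,J)$ for $j=1,2$.

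A central element of $E$ induces the identity on the cohomology of $E$ with any coefficients [1, III.8]. Hence $\gamma-1$ is both bijective and zero on $H^i(E,H^j(X,J))$, for $j=1,2$ and all $i$. These groups therefore vanish. The Lyndon–Hochschild–Serre spectral sequence gives the claim. ∎

**Proposition 11.** *For every abelian group $J$ with trivial action, the inflation maps from $H^2(S,J)$ to $H^2(G,J)$ and to $H^2(H,J)$ are isomorphisms.*

*Proof.* We apply Lemma 10 twice.

First take $X=N$, $E=S$ and $\gamma=s$. The group $N'=A$ is central in $N$ and is fixed pointwise by $s$. On the two summands of
$$N^{\rm ab}=(V/A)\oplus\langle t\rangle,$$
the element $s$ acts by the scalars $q$ and $q^{-1}$ in $\mathbb F_p$. So it has no nonzero fixed point on $N^{\rm ab}$ or on $N^{\rm ab}\otimes N'$.

Since $q^2\not\equiv1\pmod p$, its fixed space on $\Lambda^2N^{\rm ab}$ is $(V/A)\otimes\langle t\rangle$. The commutator map is injective on this space, because $t-1$ induces an isomorphism $V/A\to A$. Thus inflation $H^2(S,J)\to H^2(\Gamma,J)$ is an isomorphism.

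Next take $X=Q$, $E=\Gamma$ and $\gamma=\tau$, with either action. By (6), the eigenvalues of $\tau$ on the $\mathbb F_q$-spaces $Q^{\rm ab}$ and $Q'$ have the forms $\omega^{q^i}$ and $\omega^{2q^j}$ respectively. So its eigenvalues on $\Lambda^2Q^{\rm ab}$ and on $Q^{\rm ab}\otimes Q'$ have the forms
$$\omega^{q^i+q^j}\qquad\text{and}\qquad\omega^{q^i+2q^j}.$$
If one of these were $1$, then $-1$ or $-2$ would be a power of $q$ modulo $p$. Cubing would give $p\mid2$ or $p\mid9$, contrary to $p\ge7$. So inflation from $\Gamma$ to $G$, and from $\Gamma$ to $H$, is an isomorphism. ∎

### Proof of Theorem B

The groups $G$ and $H$ of Case II have odd order. They are not isomorphic, by Proposition 5.

Let $R$ be a commutative ring. By Proposition 11, the map
$$\psi=\operatorname{inf}_S^H\circ(\operatorname{inf}_S^G)^{-1}:H^2(G,R^\times)\longrightarrow H^2(H,R^\times)$$
is a group isomorphism. Any class and its image under $\psi$ are represented by the inflations of a single normalized cocycle $\alpha\in Z^2(S,R^\times)$.

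The twisted group ring $R^{\operatorname{inf}\alpha}G$ is the $S$-graded $R$-module $RG$ with multiplication
$$v*v'=\alpha(a,a')\,vv'$$
for $v,v'$ homogeneous of degrees $a,a'\in S$. The same description holds for $H$.

The isomorphism of Proposition 9, tensored with $R$, preserves degrees and the untwisted product. It therefore preserves $*$, and gives an $R$-algebra isomorphism $R^{\operatorname{inf}\alpha}H\cong R^{\operatorname{inf}\alpha}G$. Hence $G\sim_RH$. ∎
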